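\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}
\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\N{{\mathbb N}} \def\Gm{{\mathbb G}_m}
\def\cA{{\cal A}} \def\cC{{\cal C}} \def\cG{{\cal G}}
\def\cB{{\cal B}} \def\cM{{\cal M}} \def\cL{{\cal L}}
\def\p{{\mathfrak p}} \def\fa{{\mathfrak a}} \def\fm{{\mathfrak m}}
\def\fM{{\mathfrak M}} \def\e{{\bf e}} \def\Nm{{\rm N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Res}{Res}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\rem}{\medskip\noindent{\bf Remark:} }

\begin{document}
\title{A Selberg--Delange Theorem for Algebraic Tori and Applications}
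\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract.}
We sum a nonnegative Frobenian multiplicative function over the rational
points of height at most $B$ on an arbitrary torus over a number field.
The main term is $cB^a(\log B)^{b-1}(\log\log B)^\ell$, with exponents given
by polyhedral data. We deduce the asymptotic formula of Moerman's conjecture
on $\cM$-points, with a power saving, for all proper toric pairs, split or not.
We also remove the anisotropy hypothesis from Loughran's theorem on
Serre's problem.

\medskip\noindent
{\bf Mathematics Subject Classifications:} 14G05, 11N37, 11D45, 14M25, 14F22.\\
{\bf Key words:} algebraic tori, Euler products, Manin's conjecture,
Campana points, norm forms, Brauer groups.}

\bigskip\noindent{\bf Introduction:}\medskip

Batyrev and Tschinkel \cite{BT} counted the rational points of bounded height
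on a toric variety over a number field. Much less is known when the points
must satisfy a condition at every prime. Two problems of this kind have
remained open for general tori.

In the first, one prescribes the multiplicities with which a point may meet
the boundary. For the log-anticanonical height, Pieropan and Schindler
\cite{PS} counted Campana points on split toric varieties, and Shute and
Streeter \cite{SS} counted geometric Campana and Darmon points on nonsplit
ones. Weak Campana points, which lie outside the conjecture of \cite{PSTV},
were counted by Streeter \cite{St} for certain Galois norm forms. Moerman
united these questions in a Manin-type conjecture for $\cM$-points
\cite[Conjecture 1.4]{M1}, and proved it for split toric varieties over $\Q$
\cite{M2}.

The second is Serre's problem \cite{Se}: how often does a Brauer class
specialize to zero? Loughran \cite[Theorem 1.1]{L} answered it for algebraic
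classes on anisotropic tori, and asked for the extension to all tori. The
obstacle that he identified is that Poisson summation then produces a
multiple integral with branch point singularities. The case of $\Gm$ over
$\Q$ is in \cite{BN}. More recently, Mitankin, Sch\"afer, Schindler and
Wilsch \cite{MSSW} obtained the predicted exponent for a class of families
over split toric bases, under a convergence condition.

We solve both problems by one mean value theorem, proved in Section 1.
Theorem \ref{main} gives the main term for any torus, any big height and any
nonnegative Frobenian weight. Theorem \ref{power} gives a power saving when
the leading weights equal $1$. We factor the Euler product along a face of
its Newton polyhedron, as is done for split tori over $\Q$ in \cite{BEL}.
There, and in \cite{M2}, one then applies the Tauberian theorem of \cite{dlB},
which requires poles. We instead read the factorization as a convolution of
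measures on the id\`ele class group of the torus. Each factor equidistributes
by a one variable argument, and what remains is a real integral over a
polyhedron. No contour is moved.

The first application (Section 2) is Theorem \ref{mpoints}. It proves
Moerman's asymptotic formula for all smooth proper toric pairs over all
number fields. As an illustration, \S2.2 counts the powerful values of the
norm form of any \'etale algebra over $\Q$. In the rigid case Moerman also
predicts the constant. We compute it in Proposition \ref{constant}, but do
not compare the two normalizations.

The second application (Section 3) is Theorem \ref{serre}, which answers
Loughran's question. For isotropic tori his formula is not always correct,
and we determine exactly when it is. Other families that violate it, one
with a factor $\log\log B$, appear in \cite{BLS,Wil}. As in \cite{L},
transcendental classes are not treated.

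\medskip\noindent{\bf Notations:}
\begin{enumerate}
\item $T$ is a torus of positive dimension over a number field $k$. It is
split by a finite Galois extension $K/k$ with group $G$. Its cocharacter and
character lattices are $N$ and $N^\vee$, and $G_n$ is the stabilizer of
$n\in N$. We set $V=N_\R^G$ and $V^\vee=(N^\vee_\R)^G$, and write
$\bar n\in V$ for the average of the orbit of $n$.
\item Above each place $v$ we fix a place of $K$, to which we extend the
normalized absolute value $|\cdot|_v$. The proper homomorphism
$\lambda_v:T(k_v)\to N_\R$ is defined by
$\langle m,\lambda_v(t)\rangle=-\log|m(t)|_v$. The product formula gives
$\sum_v\overline{\lambda_v(t)}=0$ on $T(k)$.
\item $S$ is a finite set of places containing the infinite places and those
ramified in $K$, and $T_S=\prod_{v\in S}T(k_v)$. A place $v\notin S$ has norm
$q_v$ and Frobenius $\sigma_v\in G$. The map $\ord_v=\lambda_v/\log q_v$
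identifies $T(k_v)/T(O_v)$ with $N^{\sigma_v}$.
\item $\Sigma$ is a complete regular $G$-stable fan in $N_\R$.
{\it Piecewise linear} means linear on each cone of $\Sigma$.
\item $\N_0=\{0,1,\dots\}$ and $\R_+=[0,\infty)$. We write $|u|=\sum u_j$ for
$u\in\R_+^J$, $\|\cdot\|$ for a Euclidean norm, and $\delta_y$ for a Dirac
mass. The small constant $\eta>0$ may decrease from line to line. Implied
constants may depend on the torus, the height and the weight.
\end{enumerate}

\section{Mean values of multiplicative functions on tori}

The two main results are stated in \S1.1. The arithmetic part of their proofs
is in \S1.2 and the polyhedral part in \S1.3. These are combined in
\S\S1.4 and 1.5.

\subsection{The exponents}

Let $\varphi$ be a $G$-invariant piecewise linear function, positive on
$N_\R\setminus\{0\}$.

\begin{Definition}
A height of type $\varphi$ is a function
$$H(t)=H_S(t)\prod_{v\notin S}q_v^{\varphi(\ord_vt)},$$
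where $H_S:T_S\to(0,\infty)$ is continuous and
$\log H_S-\sum_{v\in S}\varphi\circ\lambda_v$ is bounded.
\end{Definition}

A big class on the toric variety of $\Sigma$ is represented by a
$G$-invariant boundary $\Q$-divisor with positive coefficients. Let $\varphi$
take these values on the primitive generators of the rays. Then every adelic
height for that class has type $\varphi$, once $S$ is large enough.

\begin{Definition}
A Frobenian weight is a function
$$f(t)=f_S(t)\prod_{v\notin S}F(\sigma_v,\ord_vt).$$
Here $f_S:T_S\to\R_+$ is bounded and continuous. The function $F\geq0$ is
defined and bounded on the pairs $(\sigma,n)$ with $\sigma\in G_n$, and
satisfies $F(\sigma,0)=1$ and
$F(\gamma\sigma\gamma^{-1},\gamma n)=F(\sigma,n)$ for $\gamma\in G$.
\end{Definition}

We may always enlarge $S$, absorbing factors into $H_S$ and $f_S$. Let $\cA$
be the set of $n\neq0$ such that $F(\sigma,n)>0$ for some $\sigma$. We assume
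that
\begin{equation}\label{proper}
\mbox{\it every ray of $\Sigma$ contains a point of $\cA$.}
\end{equation}
Set
\begin{equation}\label{defa}
a=\min\{t\in\R:\ t\varphi+m\geq1\mbox{ on }\cA\mbox{ for some }m\in V^\vee\}.
\end{equation}
Call $a\varphi+m$ {\it extremal} if it is $\geq1$ on $\cA$. Let $\cA_0$ be the
set of $n\in\cA$ at which every extremal function equals $1$.

\begin{Lemma}\label{lp}
The minimum $a$ exists and is positive. There are an extremal $\psi$ and
$\kappa\in(0,1)$ such that:

(i) $\psi(n)\gg\|n\|$ on $N_\R$;

(ii) $\psi=1$ on $\cA_0$, and $\psi\geq1+\kappa$ on $\cA\setminus\cA_0$;

(iii) $\cA_0$ is finite and nonempty, and $\sum_{n\in\cA_0}c_n\bar n=0$ with
all $c_n>0$.
\end{Lemma}

\pf By Dickson's lemma, the points of $\cA$ in each cone have finitely many
minimal elements for the order defined by that cone. A piecewise linear
function that is $\geq1$ at all these elements is positive on the rays, by
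(\ref{proper}), and hence is $\geq1$ on $\cA$. So (\ref{defa}) is a finite
linear program. It is feasible because $\varphi>0$. Every feasible $t$ is
positive, because $t\varphi+m$ is positive at both $n$ and $-n$. Thus $a$
exists and $a>0$.

Take $\psi$ in the relative interior of the polyhedron of extremal functions.
Then (i) holds and $\cA_0=\{n\in\cA:\psi(n)=1\}$. This gives (ii) and the
finiteness of $\cA_0$. If $\cA_0$ were empty, $\psi/(1+\kappa)$ would
contradict the minimality of $a$. If there were no relation as in (iii),
Stiemke's lemma would give $m\in V^\vee$ that is nonnegative and not
identically zero on $\cA_0$. By (i) and (ii), $\psi+\varepsilon m$ would be
extremal for small $\varepsilon>0$, contrary to the definition of $\cA_0$.
\epf

\rem Suppose that $t\varphi\geq1$ on $\cA$, with equality at a point of $\cA$
on each ray. Then
\begin{equation}\label{easy}
a=t,\qquad \cA_0=\{n\in\cA:t\varphi(n)=1\}.
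\end{equation}
Indeed, the last set spans $N_\R$ positively, so it satisfies a relation with
positive coefficients. It suffices to add the constraints in (\ref{defa})
with these coefficients.\medskip

Let $n_1,\dots,n_J$ represent the $G$-orbits in $\cA_0$. Set $G_j=G_{n_j}$ and
$$z_j=\frac1{|G_j|}\sum_{\sigma\in G_j}F(\sigma,n_j)>0,\qquad
\cC=\Big\{u\in\R_+^J:\ \sum_ju_j\bar n_j=0\Big\}.$$
For a face $\Phi$ of $\cC$, let $I(\Phi)$ be the set of $j$ such that $u_j$
does not vanish identically on $\Phi$. By Lemma \ref{lp},
$I(\cC)=\{1,\dots,J\}$. Define
\begin{equation}\label{defb}
b(\Phi)=\dim\Phi+\sum_{j\in I(\Phi)}(z_j-1),\qquad b=\max_{\Phi\neq0}b(\Phi).
\end{equation}
A nonzero face is {\it critical} if $b(\Phi)=b$. Let $\ell+1$ be the largest
number of members of a chain of critical faces.

\begin{Theorem}\label{main}
Let $H$ be a height of type $\varphi$. Let $f$ be a Frobenian weight that
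satisfies (\ref{proper}) and is not identically zero on $T(k)$. Then there is
$c>0$ such that
$$\sum_{t\in T(k),\ H(t)\leq B}f(t)\ \sim\
c\,B^a(\log B)^{b-1}(\log\log B)^\ell\qquad(B\to\infty).$$
\end{Theorem}

Call a function $h$ on $T_S$ {\it Lipschitz} if it is invariant under an open
subgroup of $\prod_{v\in S,\,v\nmid\infty}T(k_v)$, and
$h(xy)-h(x)\ll{\rm dist}(y,1)$ uniformly for $x\in T_S$ and $y$ near $1$ in
$\prod_{v|\infty}T(k_v)$.

\begin{Theorem}\label{power}
Suppose in addition that $F(\sigma,n)=1$ whenever $n\in\cA_0$, and that $f_S$
and $\log H_S$ are Lipschitz. Then $b=\dim\cC$ and $\ell=0$. Moreover, there
are $\theta>0$ and a polynomial $P$ of degree $b-1$ such that
$$\sum_{t\in T(k),\ H(t)\leq B}f(t)=B^aP(\log B)+O(B^{a-\theta}).$$
\end{Theorem}

By the product formula, $H^a$ agrees on $T(k)$ with a height of type $\psi$.
This change preserves the Lipschitz condition. {\it For the rest of Section 1
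we therefore assume $a=1$ and $\varphi=\psi$.} We also enlarge $S$ so that
$q_v>\sup F$ for $v\notin S$. Hypothesis (\ref{proper}) will not be needed
again: we use only properties (i)--(iii) of Lemma \ref{lp}.

\subsection{Factoring the Euler product}

Class groups will be written additively. Put
$$C=T({\mathbb A}_k)\Big/T(k)\prod_{v\notin S}T(O_v).$$
The map $\sum_v\bar\lambda_v:C\to V$ has compact kernel $C^1$
(see \cite{Ono}). It has a section, obtained by evaluating the cocharacters in
$N^G$ at positive real numbers, embedded diagonally at the infinite places.
Thus
$$\cG:=C\times\R=C^1\times V\times\R.$$
We set $\e=(0,0,1)$, and write $\|y\|$ for the length of the component of
$y\in\cG$ in $V\times\R$.

For $v\notin S$ and $n\in N^{\sigma_v}$, let $[v,n]\in\cG$ be the pair formed
by the class of $n$ in $C$ and the number $\psi(n)\log q_v$. The Euler product
to be studied is the infinite convolution $\nu$ of the measures
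$$\nu_v=\sum_{n\in N^{\sigma_v}}F(\sigma_v,n)\,q_v^{-\psi(n)}\,\delta_{[v,n]}
\qquad(v\notin S).$$
Only finitely many of its atoms have last coordinate below a given bound.

Let $k_j=K^{G_j}$, and let $C_j$ be its id\`ele class group modulo the local
units outside $S$. The diagonal positive reals give $C_j=C_j^1\times\R$ with
$C_j^1$ compact. We normalize the real coordinate $u$ so that the class
$[\fa]$ of an ideal prime to $S$ has $u=\log\Nm\fa$. For $\p$ outside $S$ set
$g_j(\p)=F({\rm Frob}_\p,n_j)$, where ${\rm Frob}_\p\in G_j$. Extend $g_j$
completely multiplicatively to the integral ideals prime to $S$, and put
$$\nu_j=\sum_\fa\frac{g_j(\fa)}{\Nm\fa}\,\delta_{[\fa]}.$$

The morphism $\Nm_{k_j/k}\circ n_j:\Res_{k_j/k}\Gm\to T$, together with the
coordinate $u$, defines $\pi_j:C_j\to\cG$. It maps $C_j^1$ into $C^1$, and
sends $u\in\R$ to $u(\bar n_j,1)\in V\times\R$. We set
$$\mu=\pi_{1*}\nu_1*\cdots*\pi_{J*}\nu_J,\qquad
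Au=\sum_ju_j(\bar n_j,1)\quad(u\in\R^J).$$

Let $U_j$ be the closed subgroup of $C_j^1$ generated by the first coordinates
of the $[\p]$ with $g_j(\p)>0$. Put $U=\sum_j\pi_j(U_j)$ and
$\cG_0=U\times A(\R^J)$. This closed subgroup supports $\mu$. It contains
$\R\e$, because $\cC\neq0$.

\begin{Lemma}\label{factor}
We have $\nu=\mu_0*\mu$, where $\mu_0$ is a signed measure with
$\int e^{\eta\|y\|}d|\mu_0|<\infty$ and $\mu_0(\cG)>0$. If $\cA=\cA_0$, then
$\mu_0$ is supported on $\cG_0$.
\end{Lemma}

\pf Let $\mu_{0,v}$ be the convolution of $\nu_v$ with all the measures
$$\delta_0-g_j(\p)\Nm\p^{-1}\delta_{\pi_j[\p]}
\qquad(1\leq j\leq J,\ \ \p\mbox{ a prime of $k_j$ above }v).$$
Expand this product. A term with last coordinate $s\log q_v$ has coefficient
$O(q_v^{-s})$ and sits at a point with $\|y\|\ll s\log q_v$. By
Lemma \ref{lp}(i), the number of terms with $s\leq R$ is bounded by a
polynomial in $R$, uniformly in $v$.

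The primes of $k_j$ of degree one over $v$ correspond to the cosets
$\gamma G_j$ fixed by $\sigma_v$, that is, to the points
$\gamma n_j\in N^{\sigma_v}$. For such a prime, $\pi_j[\p]=[v,\gamma n_j]$ and
$$g_j(\p)=F(\gamma^{-1}\sigma_v\gamma,n_j)=F(\sigma_v,\gamma n_j).$$
So the terms with $s=1$ cancel. Apart from $\delta_0$, all other terms have
$s\geq1+\kappa$. For small $\eta$ it follows that
$$\int e^{\eta\|y\|}\,d|\mu_{0,v}-\delta_0|\ll q_v^{-1-\kappa/2}.$$
Hence the product $\mu_0$ of the $\mu_{0,v}$ converges absolutely in the
Banach algebra of measures with this weight. Its mass is positive, because
$g_j(\p)<\Nm\p$ makes the mass of each factor positive. If $\cA=\cA_0$, every
factor is supported on $\cG_0$.
\epf

The next lemma is proved by Wirsing's method \cite{Wir}. We write $dx$ for the
Haar probability measure on $U_j$.

\begin{Lemma}\label{onevar}
The limit
$c_j=\Gamma(z_j)^{-1}\lim_{s\downarrow0}s^{z_j}\sum_\fa g_j(\fa)\Nm\fa^{-1-s}$
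exists and is positive. For every continuous $h$ on $C_j^1\times[0,1]$,
$$\lim_{w\to\infty}w^{1-z_j}\int_{w\leq u<w+1}h(x,u-w)\,d\nu_j(x,u)
=c_j\int_0^1\!\int_{U_j}h\,dx\,du.$$
\end{Lemma}

\pf Write $g=g_j$ and $z=z_j$. View a character $\chi$ of $C_j^1$ as a Hecke
character trivial on the diagonal positive reals. We claim that
\begin{equation}\label{pnt}
\sum_{\Nm\p\leq y}g(\p)\chi(\p)\log\Nm\p=(z_\chi+o(1))y,
\end{equation}
where $z_\chi=z$ if $\chi$ is trivial on $U_j$, and $\Re z_\chi<z$ otherwise.

For $\chi$ of finite order this is Chebotarev's theorem. Indeed, all the
extensions involved are unramified outside $S$. So one prime with $g(\p)>0$
and $\chi(\p)\neq1$ gives a positive density of such primes.

For $\chi$ of infinite order, use Artin's theorem to write the class function
$g$ as a linear combination of characters induced from cyclic subgroups. Up to
$o(y)$, the sum (\ref{pnt}) becomes a combination of prime sums of Hecke
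characters of intermediate fields. These characters have infinite order and
are trivial on the diagonal positive reals. By Hecke's prime ideal theorem
\cite[Ch.~XV]{Lang}, each sum is $o(y)$. Thus $z_\chi=0$, and the claim holds.

By Chebotarev's theorem in its analytic form,
$\sum_\p g(\p)\Nm\p^{-1-s}-z\log(1/s)$ has a finite limit as $s\downarrow0$.
This gives $c_j$. Put
$$M_\chi(w)=\sum_{\Nm\fa\leq e^w}\frac{g\chi(\fa)}{\Nm\fa},\qquad
W_\chi(w)=e^{-w}\sum_{\Nm\fa\leq e^w}g\chi(\fa)\log\Nm\fa.$$
Karamata's theorem gives $M_1(w)\sim c_jw^z/z$. In particular
$M_1(w)-M_1(w-R)=o(w^z)$ for fixed $R$. Now write $\log\Nm\fa$ as a sum over
the prime powers dividing $\fa$, and apply (\ref{pnt}). Higher prime powers
add only $o(y)$ to (\ref{pnt}), since $g$ is bounded and $g(\p)<\Nm\p$. We get
$$W_\chi(w)=z_\chi M_\chi(w)+o(w^z).$$

Let $Y(w)=\int_1^wW_\chi(t)\,dt/t$. Partial summation gives
$M_\chi=Y+o(w^z)$, so that $wY'=z_\chi Y+o(w^z)$. If $\Re z_\chi<z$, then
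integrating $(w^{-z_\chi}Y)'$ gives $Y=o(w^z)$, and hence $W_\chi=o(w^z)$. If
$\chi$ is trivial on $U_j$, then $W_\chi=W_1\sim c_jw^z$.

A last partial summation proves the lemma when $h$ is the product of $\chi$
and the indicator of an interval. Linear combinations of such functions
approximate any continuous $h$ uniformly.
\epf

\subsection{An integral over a polyhedron}

Set $\Xi(L)=L^{b-1}(\log L)^\ell$. For $I\subset\{1,\dots,J\}$, put
$$\omega_I(u)=\prod_{j\in I}u_j^{z_j-1},\qquad \cC_I=\cC\cap\R^I.$$
We write $\omega$ for $\omega_{\{1,\dots,J\}}$. The cone $\cC_I$ is a face of
$\cC$. If it is nonzero, define $b_I,\ell_I,\Xi_I$ as before, using only the
faces of $\cC_I$. Then either $\Xi_I=\Xi$ or $\Xi_I=o(\Xi)$. Moreover,
\begin{equation}\label{small}
\Xi_I=o(\Xi)\quad\mbox{if $\cC$ is critical and $I\neq\{1,\dots,J\}$},
\end{equation}
because $\cC$ can then be added to any chain of critical faces inside $\cC_I$.

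The decomposition in the next proof is a version of Hepp's sectors
\cite{Hepp}.

\begin{Lemma}\label{poly}
Let $Q\subset[1,\infty)^I$ be a polyhedron with nonempty interior and with
recession cone $\cC_I\neq0$. There is $c_Q>0$ such that, for fixed
$\alpha<\beta$,
$$\int_{u\in Q,\ L+\alpha\leq|u|\leq L+\beta}\omega_I(u)\,du\ \sim\
c_Q(\beta-\alpha)\,\Xi_I(L)\qquad(L\to\infty).$$
\end{Lemma}

\pf Take a barycentric subdivision of the closed cone over $Q\times\{1\}$. The
faces of this cone at infinity are the faces of $\cC_I$. So, up to null sets,
$Q$ is a finite disjoint union of pieces
$$\Delta+\R_+r_1+\cdots+\R_+r_s.$$
Here $\Delta\subset Q$ is a simplex of dimension $\#I-s$. Each $r_i$ satisfies
$|r_i|=1$ and lies in the relative interior of a face $\Phi_i$ of $\cC_I$,
with $\dim\Phi_i=i$ and $\Phi_1\subset\cdots\subset\Phi_s$. Every chain of
nonzero faces is contained in the flag of some piece. We may ignore the
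bounded pieces.

On a given piece write $u=v+\sum t_ir_i$ with $v\in\Delta$. The Jacobian is
constant. Put
$$T_i=1+t_i+\cdots+t_s,\qquad T_{s+1}=1,\qquad x_i=\log(T_i/T_{i+1})\geq0.$$
Then $|u|=|v|+T_1-1$. For $j\in I$, let $i$ be the first index with
$j\in I(\Phi_i)$, or $i=s+1$ if there is none. The coordinate $r_{lj}$ is
positive exactly when $l\geq i$. Therefore
$$\frac{u_j}{T_i}=\frac{v_j}{T_i}+\sum_{l\geq i}r_{lj}\frac{T_l-T_{l+1}}{T_i}$$
is a convex combination of positive numbers, with coefficients that are
polynomials in the $e^{-x_l}$. Writing $b_i=b(\Phi_i)$ and $b_0=0$, we obtain
$$\omega_I(u)=\Omega(v,e^{-x_1},\dots,e^{-x_s})
\prod_{i=1}^sT_i^{\,b_i-b_{i-1}-1},$$
where $\Omega$ is continuous and positive on $\Delta\times[0,1]^s$. For fixed
$v$ and $T_1$, the integral over $T_2,\dots,T_s$ is thus
\begin{equation}\label{sector}
T_1^{\,b_I-1}\int_{x\in\R_+^s,\ |x|=\log T_1}\Omega\cdot
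\exp\Big(-\sum_i(b_I-b_i)x_i\Big)\,dx_2\cdots dx_s.
\end{equation}

Suppose that exactly $p$ of the $b_i$ equal $b_I$. If $p=0$, the integral in
(\ref{sector}) tends to $0$. If $p\geq1$, fix the $x_i$ with $b_i<b_I$. The
remaining variables range over a simplex of volume
$\sim(\log T_1)^{p-1}/(p-1)!$. Outside a vanishing proportion of this simplex,
they all tend to infinity. By dominated convergence, the integral is
$\sim c(v)(\log T_1)^{p-1}$, uniformly in $v$, with $c(v)$ continuous and
positive.

The largest $p$ that occurs is $\ell_I+1$. It remains to integrate over $v$,
and over $T_1$ in an interval of length $\beta-\alpha$ at bounded distance
from $L$.
\epf

\begin{Proposition}\label{limit}
There is a positive measure $\Lambda$ on $\cG$ such that
$$\lim_{L\to\infty}\frac1{\Xi(L)}\int\Psi(y-L\e)\,d\mu(y)=\int\Psi\,d\Lambda$$
for every continuous $\Psi$ with $\Psi(y)\ll e^{-\eta\|y\|}$. If $\cC$ is
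critical, then $\Lambda$ is a nonzero Haar measure on $\cG_0$.
\end{Proposition}

\pf {\it Step 1: an upper bound.} By Lemma \ref{onevar}, the strip
$w\leq u<w+1$ has $\nu_j$-mass $O((1+w)^{z_j-1})$. Hence, for $R\geq1$ and
$L\geq3$,
\begin{equation}\label{upper}
\mu\{y:\|y-L\e\|\leq R\}\ll
\int_{\substack{u\in\R_+^J\\ \|Au-L\e\|\ll R}}\prod_j(1+u_j)^{z_j-1}du
\ll R^{O(1)}\,\Xi(L).
\end{equation}
For the second bound, substitute $u_j=R(u_j'-1)$. Then
$1\leq u_j'\leq1+u_j\leq Ru_j'$ and $\|Au'-(L/R)\e\|\ll1$. Lemma \ref{poly}
bounds the integral by $R^{O(1)}\Xi(3+L/R)$, which is enough. By
(\ref{upper}), we may assume that $\Psi$ has compact support.

{\it Step 2: smoothing.} For an integer $Y\geq1$, let $\nu_j^Y$ equal $\nu_j$
on $u<Y$, and equal $c_ju^{z_j-1}dx\,du$ on $u\geq Y$. These measures satisfy
the strip bound uniformly in $Y$. Define $\mu^Y$ from them as $\mu$ was
defined from the $\nu_j$.

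Replace the $\nu_j$ by the $\nu_j^Y$ one at a time. Fix the other variables,
restrict the integrand to a strip $w\leq u_j<w+1$, and translate this strip to
$C_j^1\times[0,1]$. The resulting functions form a bounded equicontinuous
family, on which the convergence in Lemma \ref{onevar} is uniform. So the
error on the strip is at most $\varepsilon(Y)w^{z_j-1}$, where
$\varepsilon(Y)\to0$. It is zero unless the strip meets the support of the
integrand. The second bound in (\ref{upper}) now gives
$$\int\Psi(y-L\e)\,d(\mu-\mu^Y)(y)\ll\varepsilon(Y)\,\Xi(L).$$
It therefore suffices to prove that the limit exists for each $\mu^Y$.

{\it Step 3: the limit.} Split the integral according to $I=\{j:u_j\geq Y\}$.
Integrate over the compact groups and over the variables with $j\notin I$.
This leaves
\begin{equation}\label{term}
\int_{[Y,\infty)^I}\Psi_I(Au-L\e)\,\omega_I(u)\,du,
\end{equation}
where $\Psi_I$ is continuous with compact support on $V\times\R$. If
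$\cC_I=0$, this vanishes for large $L$. Otherwise, approximate $\Psi_I$
uniformly by step functions on boxes in
${\rm span}(\bar n_j:j\in I)\times\R$. Lemma \ref{poly} applies to each box
that contributes. It shows that (\ref{term}), divided by $\Xi_I(L)$, has a
finite limit. This proves the first assertion.

Now let $\cC$ be critical. By (\ref{small}), only $I=\{1,\dots,J\}$
contributes. For the same reason, a region in which some $u_j$ is bounded
contributes nothing to this term. So its limit does not depend on $Y$, and it
equals $\int\Psi\,d\Lambda$. The measure $\Lambda$ is nonzero by
Lemma \ref{poly}. It is supported on $\cG_0$ and invariant under $U$. A fixed
translation of $u$ changes the domain in (\ref{term}) by a negligible region,
and multiplies $\omega$ by $1+O(1/Y)$. Letting $Y\to\infty$, we see that
$\Lambda$ is also invariant under $A(\R^J)$.
\epf

\subsection{The main term}

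\noindent{\bf Proof of Theorem \ref{main}:} Consider the measure
$$\fm=\sum_{t\in T(k)}f(t)H(t)^{-1}\delta_{\log H(t)}$$
on $\R$. For $h\in C_c(\R)$, define a function on $\cG=C\times\R$ by
$$\Theta_h(\xi,u)=\sum_{x\in T_S,\ [x]=-\xi}
\frac{f_S(x)}{H_S(x)}\,h(u+\log H_S(x)).$$
The map $T_S\to C$ is open, with discrete kernel $T(O_S)$. Put
$r(x)=1+\sum_{v\in S}\|\lambda_v(x)\|$. Each coset of the kernel contains
$O(R^{O(1)})$ points with $r(x)\leq R$, uniformly in the coset. Also
$H_S(x)\gg e^{\eta r(x)}$, and a nonzero term has $\|(\xi,u)\|\ll r(x)$. Hence
$\Theta_h$ is continuous and $O(e^{-\eta\|y\|})$. By Lemma \ref{factor}, so is
$$\Psi_h(y)=\int\Theta_h(y+y')\,d\mu_0(y').$$

The map $t\mapsto(t,(\ord_vt)_v)$ identifies $T(k)$ with the kernel of
$T_S\times\bigoplus_{v\notin S}N^{\sigma_v}\to C$. Consequently
\begin{equation}\label{unfold}
\int h(w-L)\,d\fm(w)=\int\Theta_h(y-L\e)\,d\nu(y)=\int\Psi_h(y-L\e)\,d\mu(y).
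\end{equation}
By Proposition \ref{limit}, this quantity divided by $\Xi(L)$ has a limit. The
limit is a positive linear functional of $h$. It is translation invariant,
since $\Xi(L+\alpha)\sim\Xi(L)$. So it equals $c\int h$ for some $c\geq0$.

In particular $\fm([w,w+1])\ll\Xi(w)$ for $w\geq3$. We can therefore
approximate $e^w1_{w\leq0}$ by compactly supported continuous functions, and
obtain
$$\sum_{H(t)\leq e^L}f(t)=\int_{w\leq L}e^w\,d\fm(w)=(c+o(1))\,e^L\,\Xi(L).$$

It remains to prove $c>0$. Choose $t_0$ with $f(t_0)>0$, and enlarge $S$ so
that $t_0\in T(O_S)$. Let $\Phi$ be the largest member of a longest chain of
critical faces. Replace $F(\sigma,n)$ by $0$ unless $n=0$ or $n\in Gn_j$ for
some $j\in I(\Phi)$. This can only decrease the sum, and it preserves
properties (i)--(iii) of Lemma \ref{lp}. The new cone is $\Phi$, so $b$ and
$\ell$ are unchanged.

We may thus assume that $\cA=\cA_0$ and that $\cC$ is critical. Then $\mu_0$
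is supported on $\cG_0$, and $\Lambda$ is a Haar measure on $\cG_0$. Hence
$$c\int h=\int\Psi_h\,d\Lambda=\mu_0(\cG)\int_{\cG_0}\Theta_h\,d\Lambda.$$
Take $h\geq0$ with $h(\log H_S(t_0))>0$. Then $\Theta_h$ is continuous and
nonnegative, and $\Theta_h(0)>0$. So $c>0$.
\epf

\begin{Proposition}\label{constant}
Suppose that $\cC$ is the only critical face and that $\cA_0$ spans $N_\R$.
Fix a Lebesgue measure on $V$, and let $\tau$ be the Haar measure on
$T({\mathbb A}_k)$ that induces it through $T({\mathbb A}_k)/T(k)\to V$. Let
${\cal I}$ be the integral of $\omega$ over $\R_+^J\cap A^{-1}(\e)$, for the
quotient of the Lebesgue measures on $\R^J$ and $V\times\R$. Then $C^1/U$ is
finite and, with the normalization $\varphi=\psi$,
$$c=\frac{{\cal I}}{\prod_j\Gamma(z_j)}\sum_{\chi\in\widehat{C^1/U}}\
\lim_{s\downarrow0}s^{z_1+\cdots+z_J}
\int_{T({\mathbb A}_k)}f\chi H^{-1-s}\,d\tau.$$
\end{Proposition}

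\pf By the proof of Lemma \ref{onevar}, a character trivial on $U_j$ has
finite order. A finite group of such characters defines an extension in which
a fixed set of primes of positive density splits, so its order is bounded.
Thus $C_j^1/U_j$ is finite. The morphism $\prod_j\Res_{k_j/k}\Gm\to T$ is
surjective, so it has open image in $T_S$, and hence in $C$. Therefore $C^1/U$
is finite.

In (\ref{sector}), only pieces with $\Phi_s=\cC$ contribute. On them
$u_j\gg T_1e^{-x_1-\cdots-x_{s-1}}$ for all $j$, and the integrand decays
exponentially in $x_1,\dots,x_{s-1}$. So the region $\min u_j<\varepsilon L$
is negligible as $\varepsilon\to0$. Rescaling its complement by $L$ shows that
$\Lambda$ has density ${\cal I}\prod_jc_j\sum_\chi\bar\chi$ with respect to
$d\tau\,du$. Unfolding $\Theta_h$ gives
$$c={\cal I}\prod_jc_j\sum_\chi\int\chi\,d\mu_0\int_{T_S}f_S\chi H_S^{-1},$$
where $T(O_v)$ has volume $1$ for $v\notin S$. The formula follows from
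$\nu=\mu_0*\mu$ and the definition of $c_j$.
\epf

\subsection{The error term}

\noindent{\bf Proof of Theorem \ref{power}:} Here $g_j=1$ and $z_j=1$, so
$b(\Phi)=\dim\Phi$. This gives $b=\dim\cC$ and $\ell=0$.

Divide $C$ by a compact open subgroup at the finite places of $S$ under which
$f_S$ and $H_S$ are invariant. Divide each $C_j$ by a principal congruence
subgroup that maps into it. All the groups are now Lie groups with finitely
many components, and we give them invariant metrics. Let $\|h\|_*$ denote the
sum of the supremum of $|h|$ and the Lipschitz constant of $h$.

Let $h$ be Lipschitz and supported in $[-2,2]$. The argument of \S1.4 bounds
both $\Psi_h$ and its Lipschitz constant near $y$ by
$O(\|h\|_*e^{-\eta\|y\|})$.

{\it Step 1: one variable.} Let $\nu_j^0$ be the measure $c_j\,dx\,du$ on
$u\geq0$, and put $\varepsilon_j=\nu_j-\nu_j^0$ and $d_j=[k_j:\Q]$. The total
variation of $\varepsilon_j$ on each unit strip is $O(1)$. For a Lipschitz
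function $g$ on the strip, we claim that
\begin{equation}\label{lattice}
\int_{w\leq u<w+1}g\,d\varepsilon_j\ll\|g\|_*\,e^{-w/d_j}.
\end{equation}
Cut $C_j^1\times[0,1)$ into finitely many small boxes. Each box is a translate,
by the class of an ideal $\mathfrak b$, of the injective image of a region in
$(k_j\otimes\R)^\times$. Consider the ideals whose class lies in this box
shifted by $w$. They are the $\alpha\mathfrak b$, where $\alpha$ runs over the
points of a fixed lattice coset in the dilate, by $e^{w/d_j}$, of a fixed
bounded region with piecewise smooth boundary. Their contribution is thus a
Riemann sum of mesh $e^{-w/d_j}$. It differs from its integral by
$O(\|g\|_*e^{-w/d_j})$. Lemma \ref{onevar} identifies the limiting measure,
which proves (\ref{lattice}).

{\it Step 2: expansion.} Substitute $\nu_j=\nu_j^0+\varepsilon_j$ in
(\ref{unfold}). Consider the term in which $\nu_j^0$ is chosen exactly for
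$j\in I$. First integrate $\Psi_h(y+\sum_{j\notin I}\pi_jy_j)$ against the
$\varepsilon_j(y_j)$.

On a product of strips indexed by $w=(w_j)_{j\notin I}$, use (\ref{lattice})
in the variable with largest $w_j$, and the total variation in the others.
This gives
$$O\big(\|h\|_*\,e^{-\eta|w|}\,e^{-\eta\|y+Aw\|}\big).$$
The sum over $w$ is $O(\|h\|_*e^{-\eta\|y\|})$, with a smaller $\eta$. After
integration over the compact groups, the term becomes
$$E_I(L)=\int_{\R_+^I}g(Au-L\e)\,du,$$
where $g$ is continuous on $V\times\R$ and $g(y)\ll\|h\|_*e^{-\eta\|y\|}$.

We show by induction on $\#I$, for every such $g$, that $E_I(L)$ is a
polynomial up to $O(\|h\|_*e^{-\eta L})$. If $\cC_I=0$, then
$\|Au-L\e\|\gg|u|+L$, and the polynomial is $0$. Otherwise choose $r\in\cC_I$
with $|r|=1$, so that $Ar=\e$. Then
$$E_I(L)=\int_{u\geq-Lr}g(Au)\,du,\qquad\mbox{and so}\qquad
E_I'(L)=\sum_{j\in I}r_jE_{I\setminus\{j\}}(L).$$
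Integrating completes the induction. We have proved that
\begin{equation}\label{smooth}
\int h(w-L)\,d\fm(w)=P_h(L)+O(\|h\|_*e^{-\eta L})\qquad(L\geq0)
\end{equation}
for a polynomial $P_h$.

{\it Step 3: the sharp cutoff.} Let $D_h$ be the operator
$P\mapsto\int h(\alpha)P(\cdot+\alpha)\,d\alpha$ on polynomials. Fix $h_0$ with
$\int h_0=1$, so that $D_{h_0}$ is invertible. Testing $\fm$ against
translates of $h*h_0$ in two ways gives $D_{h_0}P_h=D_hP_{h_0}$. Thus
$P_h=D_hp$, where $p=D_{h_0}^{-1}P_{h_0}$ does not depend on $h$.

Bound $e^w1_{w\leq L}$ above and below by Lipschitz functions that differ from
it only on $[L-\delta,L+\delta]$. A partition of unity and (\ref{smooth}), with
$\eta<1$, give
$$\int_{w\leq L}e^w\,d\fm=\int_0^Le^wp(w)\,dw
+O\big(\delta^{-1}e^{(1-\eta)L}+\delta e^LL^{O(1)}\big).$$
Take $\delta=e^{-\eta L/2}$. This proves the formula, and Theorem \ref{main}
gives the degree of $P$.
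\epf

\section{An application to $\cM$-points}

\subsection{Moerman's conjecture for toric pairs}

Let $X$ be a smooth proper toric variety over $k$, with torus $T$ and fan
$\Sigma$. Let $D_\rho$ be the boundary divisors of $X_K$, and $n_\rho$ the
primitive generators of the rays. A {\it proper toric pair} $(X,M)$ is given
by a $G$-stable set $\fM\subset\N_0^{\Sigma(1)}$ that contains $0$ and a
positive multiple of each basis vector.

Fix a proper integral model of $X$ and of the $D_\rho$ outside a finite set of
places. A point of $T(k)$ is an {\it $\cM$-point} if, at every place of $K$
outside this set, its vector of intersection multiplicities with the $D_\rho$
lies in $\fM$.

Each $n\in N$ can be written as $\sum m_\rho(n)n_\rho$ using only the rays of
a cone that contains it. Put
$$\cA=\{n\neq0:(m_\rho(n))_\rho\in\fM\}.$$
Let $\cA_1$ be the finite set of elements of $\cA$ that are not sums of two or
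more elements of $\cA$ from a common cone.

Moerman's invariants have the following description. It is obtained from
\cite[\S2]{M2} by taking $G$-invariants.
\begin{enumerate}
\item $\Pic(X,M)_\R$ is the space of $G$-invariant functions on $\cA_1$,
modulo the restrictions of $V^\vee$. The effective cone is the image of the
nonnegative functions.
\item The canonical class is the constant $-1$. A line bundle $\cL$ with
piecewise linear function $\varphi$ has class $\varphi|_{\cA_1}$.
\item The invariant $a_M(\cL)$ is the least $t$ such that $t\varphi-1$ is
effective. The invariant $b_M(\cL)$ is the codimension of the minimal face of
the effective cone that contains $a_M(\cL)\varphi-1$.
\end{enumerate}

\begin{Theorem}\label{mpoints}
Let $(X,M)$ be a smooth proper toric pair over a number field, with an
integral model that has an $\cM$-point in $T(k)$. Let $\cL$ be a big
adelically metrized line bundle. Then the number of $\cM$-points in $T(k)$ of
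height at most $B$ is asymptotic to
$$c\,B^{a_M(\cL)}(\log B)^{b_M(\cL)-1},\qquad c>0.$$
Suppose that each metric is toric or smooth, where smooth means locally
constant at a finite place. Then this number equals
$B^{a_M(\cL)}\big(P(\log B)+O(B^{-\theta})\big)$, with $\theta>0$ and
$\deg P=b_M(\cL)-1$.
\end{Theorem}

\pf Let $F(\sigma,n)$ be the indicator of $n\in\cA\cup\{0\}$. For $S$ large
and $v\notin S$, the multiplicities of $t$ are the $m_\rho(\ord_vt)$.

At each remaining finite place, the multiplicities differ from those of the
toric model by locally constant functions on the compact space $X(k_v)$. They
are therefore invariant under an open subgroup of $T(k_v)$. So the indicator
of the $\cM$-points is a Frobenian weight with $f_S$ Lipschitz, and
(\ref{proper}) holds.

For a toric metric, the logarithm of the local height $H_v$ is
$\varphi\circ\lambda_v$, which is Lipschitz. For a smooth metric,
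$H_v(yx)/H_v(x)$ extends to a smooth positive function of
$(y,x)\in T(k_v)\times X(k_v)$ that equals $1$ at $y=1$. By compactness,
$\log H_v$ is again Lipschitz. Thus Theorems \ref{main} and \ref{power} apply.

It remains to compare the exponents. A piecewise linear function that is
$\geq1$ on $\cA_1$ is $\geq2$ on $\cA\setminus\cA_1$. Hence $a=a_M(\cL)$ and
$\cA_0\subset\cA_1$. The indicator of an orbit $Gn\subset\cA_1$ lies in the
minimal face containing $a\varphi-1$ exactly when some extremal function
exceeds $1$ at $n$, that is, when $n\notin\cA_0$. So this face has codimension
$$J-\dim{\rm span}(\bar n_1,\dots,\bar n_J)=\dim\cC=b.$$
\epf

Thus the only thin set that has to be removed is the boundary.

For example, take $G$-invariant integer weights $m_\rho\geq2$ and the
log-anticanonical height, for which $\varphi(n_\rho)=1/m_\rho$. The weak
Campana points correspond to $\cA=\{n:\varphi(n)\geq1\}$. By (\ref{easy}),
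$$a=1,\qquad b=\#\big(\{n\in N:\varphi(n)=1\}/G\big)-{\rm rank}\,N^G.$$

\subsection{How often is a norm a powerful number?}

Let $E$ be a product of $s$ number fields, of total degree $d\geq2$. Let
${\bf N}(x_1,\dots,x_d)$ be its norm form in a basis of the maximal order. The
Galois group $G$ permutes the $d$ homomorphisms $E\to\overline\Q$. For
$m\geq2$, let $J(E,m)$ be the number of its orbits on
$$\{r\in\N_0^d:\ |r|=m,\ \min_ir_i=0\}.$$
A nonzero integer is {\it $m$-full} if each of its prime factors divides it at
least $m$ times.

\begin{Corollary}
The number of primitive $x\in\Z^d$ with $\max|x_i|\leq B$ and ${\bf N}(x)$
$m$-full is
$$B^{d/m}P(\log B)+O(B^{d/m-\theta}),$$
where $\theta>0$ and $P$ has degree exactly $J(E,m)-s$. The same holds, with
another $P$, if $|{\bf N}(x)|$ is required to be a nonzero $m$-th power.
\end{Corollary}

\pf Take $T=\Res_{E/\Q}\Gm/\Gm\subset{\mathbb P}^{d-1}$. Then
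$N=\Z^d/\Z(1,\dots,1)$ and $\dim V=s-1$. Represent the elements of $N$ by
vectors $r$ with $\min r_i=0$. At a good prime $p$, a primitive $x$ with
$\ord_px=r$ has $v_p({\bf N}(x))=|r|$. The height
$$\max|x_i|=\prod_v\frac{\max|x_i|_v}{|{\bf N}(x)|_v^{1/d}}$$
has type $\varphi(r)=|r|/d$.

Multiplication by an element of $E\otimes\Q_v$ near $1$ is a linear map near
the identity. So $\log H_S$ and the conditions at the bad primes are
Lipschitz. The element $1\in E$ satisfies the conditions.

The set $\cA$ is defined by $|r|\geq m$ in the first problem, and by
$|r|\in\{m,2m,\dots\}$ in the second. In both cases (\ref{easy}) gives $a=d/m$
and $\cA_0=\{|r|=m\}$. Thus $b=J(E,m)-(s-1)$, and Theorem \ref{power} applies.
\epf

\rem For a field with Galois group $S_d$, the number $J(E,m)$ counts the
partitions of $m$ into at most $d-1$ parts. Streeter \cite{St} treated Galois
fields with $d$ prime or coprime to $m$. The case $E=\Q^d$ is in \cite{M2}, and
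for perfect $d$-th powers in \cite{BEL}.

\section{Some applications to Serre's problem}

In this section $X$ is a smooth projective toric variety over $k$, and $H$ is
any adelic anticanonical height. Let $D_1,\dots,D_J$ be the boundary divisors
that are irreducible over $k$. Let $n_j$ be the primitive generator attached
to one geometric component of $D_j$.

The weights below have $\cA=N\setminus\{0\}$. By (\ref{easy}), $a=1$ and the
$n_j$ represent the orbits in $\cA_0$. Since $\Pic(X)_\R=\R^J/V^\vee$, the cone
$\cC$ is the dual of the effective cone of $X$. Formula (\ref{defb}) becomes
\begin{equation}\label{geom}
b(\Phi)=\dim\Phi-\sum_{j:\ D_j\cdot\Phi\neq0}(1-z_j).
\end{equation}

\subsection{Zero-loci of algebraic Brauer classes}

Let $\cB$ be a finite subgroup of $\Br_1T=\ker(\Br T\to\Br T_{\bar k})$. Its
{\it zero-locus} is the set of $t\in T(k)$ such that $\alpha(t)=0$ for all
$\alpha\in\cB$. We write $\partial_j$ for the residue along $D_j$.

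\begin{Theorem}\label{serre}
Let $T$ be any torus, and suppose that the zero-locus of $\cB$ is nonempty.
Define $b$ and $\ell$ from (\ref{geom}), with $z_j=1/|\partial_j\cB|$. Then
the number of points of the zero-locus with $H(t)\leq B$ is asymptotic to
$$c\,B(\log B)^{b-1}(\log\log B)^\ell,\qquad c>0.$$
\end{Theorem}

\pf Since $\Pic T_{\bar k}=0$, we have $\Br_1T=\Br k\oplus H^2(k,N^\vee)$.
Enlarge $K$ so that each $\alpha-\alpha(1)$, for $\alpha\in\cB$, comes from
$H^2(G,N^\vee)$. Enlarge $S$ so that each $\alpha(1)$ is trivial outside $S$.
Restriction to $G_n$, followed by $n:N^\vee\to\Z$, gives a character
$$\alpha_n\in H^2(G_n,\Z)={\rm Hom}(G_n,\Q/\Z).$$
These characters are compatible with conjugation in $G$.

For a class split by an unramified extension, the residue is computed by
applying the valuation to a cocycle. At a place $v\notin S$, this shows that
the local invariant of $\alpha(t)$ is $\pm\alpha_{\ord_vt}(\sigma_v)$. At the
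divisor $D_j$, it shows that $\partial_j\alpha=\pm\alpha_{n_j}$. Here
characters of $G_j$ inject into $H^1(k(D_j),\Q/\Z)$, because $k_j$ is
algebraically closed in $k(D_j)$.

Set $F(\sigma,n)=1$ if $\alpha_n(\sigma)=0$ for all $\alpha\in\cB$, and
$F(\sigma,n)=0$ otherwise. Then $F(1,n)=1$ for all $n$, and
$z_j=1/|\partial_j\cB|$. Let $f_S$ be the indicator of the local zero-loci at
$S$; it is locally constant. A class in $\Br k$ vanishes if it vanishes at
every place. So $f$ is the indicator of the zero-locus, and
Theorem \ref{main} applies.
\epf

Let $\rho(X)$ be the Picard rank, and put $\Delta=\sum_j(1-z_j)$. Then
$b(\cC)=\rho(X)-\Delta$, which gives the following criterion.

\begin{Corollary}
Loughran's formula $cB(\log B)^{\rho(X)-1-\Delta}$ holds if and only if
$b(\Phi)<\rho(X)-\Delta$ for every proper nonzero face $\Phi$ of $\cC$. In
particular, it holds whenever $\rho(X)=1$.
\end{Corollary}

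If $T$ is anisotropic, then $\cC=\R_+^J$ and $b(\Phi)=\sum_{j\in I(\Phi)}z_j$.
The condition is then automatic, and we recover \cite[Theorem 1.1]{L}.

When the condition fails, removing a proper closed subset does not restore the
formula. Indeed, the zero-locus is stable under multiplication by $|\cB|$-th
powers, so it is Zariski dense. We may then apply Theorem \ref{main} with
$f_S$ supported near a point outside the closed subset.

\rem Several regimes occur already on the split del Pezzo surface of degree
six. Let $E/k$ be cyclic of degree $d$, and count the points
$(t_1,t_2)\in\Gm^2(k)$ whose coordinates are both norms from $E$. This is the
zero-locus of two cyclic algebras, and all six $z_j$ equal $1/d$. The three
faces given by pairs of opposite rays have $b(\Phi)=2/d-1$. Every other
nonzero face has $b(\Phi)=\#I(\Phi)/d-2$. So the count is asymptotic to a
positive multiple of
$$\begin{cases}
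B(\log B)^{6/d-3}&\mbox{if }d\leq3,\\
B(\log B)^{-3/2}\log\log B&\mbox{if }d=4,\\
B(\log B)^{2/d-2}&\mbox{if }d\geq5.
\end{cases}$$

\subsection{Locally soluble torsors}

Let $\pi:T'\to T$ be a surjective homomorphism of tori with connected kernel,
and let $K$ split both tori. Such families include multinorm equations, which
Loughran and Smeets \cite{LS} studied over anisotropic bases.

\begin{Theorem}
Let $z_j$ be the proportion of $\sigma\in G_j$ such that $n_j$ lifts to a
$\sigma$-invariant cocharacter of $T'$. Define $b$ and $\ell$ from
(\ref{geom}). Then the number of $t\in T(k)$ with $H(t)\leq B$ and
$\pi^{-1}(t)$ everywhere locally soluble is asymptotic to
$cB(\log B)^{b-1}(\log\log B)^\ell$, with $c>0$.
\end{Theorem}

\pf Let $N'$ be the cocharacter lattice of $T'$. For $S$ large and
$v\notin S$, Lang's theorem and Hensel's lemma give $\pi(T'(O_v))=T(O_v)$. So
$t\in\pi(T'(k_v))$ if and only if $\ord_vt\in\pi((N')^{\sigma_v})$.

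Let $F(\sigma,n)$ be the indicator of $n\in\pi((N')^\sigma)$. Since the kernel
is connected, $\pi(N')=N$, and hence $\cA=N\setminus\{0\}$. For $v\in S$, the
subgroup $\pi(T'(k_v))$ is open and closed. The set to be counted thus has a
Frobenian indicator, and it contains $1$. Theorem \ref{main} applies.
\epf

\end{document}
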